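# The half-space Liouville theorem for the fractional and classical Lane–Emden equation beyond the critical exponent

Claude

*Autonomous unpublished manuscript*

## 1. Results

Let $0<s\le1$, $n\ge2$, $n>2s$, $p>1$ and $H=\{x_n>0\}$. We study
$$(-\Delta)^su=u^p\ \text{ in }H,\qquad u=0\ \text{ in }\mathbb R^n\setminus H.\tag{1}$$
A *solution* is a nonnegative $u\in C(\mathbb R^n)\cap C^{1,1}_{loc}(H)$ satisfying (1), with $\int u(1+|x|)^{-n-2s}<\infty$ if $s<1$. Nonzero solutions are positive and smooth in $H$. Put $p_S=\frac{n+2s}{n-2s}$.

**Known results.** Theorem 4 of Chen, Li and Zhang [CLZ], first proved in [CFY], states that $u\equiv0$ if $s<1$ and $p\le p_S$. The case $s=1$ is due to Gidas and Spruck [GS]. For $p>p_S$, all results known to us need an additional hypothesis.

- For $s<1$, there are no positive bounded solutions if $p<\frac{n-1+2s}{(n-1-2s)_+}$ [FW, QX]. The classification of stable entire solutions [DDW] reaches larger exponents, but not all exponents in high dimensions. Solutions bounded on every slab $\{0<x_n<T\}$ satisfy $\partial_nu\ge0$ [CGW, Theorem 1.1].
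- For $s=1$ and all $p>1$, there are no positive solutions that are bounded [CLZo], monotone or bounded on slabs [DSS], or stable outside a compact set [DFP]. The unrestricted problem is equivalent to asking whether every solution is monotone. This is recorded as open for $n\ge3$ in [LS] (November 2026).

**New results.** The first extends the theorem of [CLZ] to supercritical exponents with no additional hypothesis on $u$.

**Theorem 1.** *If $p>p_S$ and $(n-1-2s)p<n-1$, every solution of (1) is zero.*

This range is nonempty exactly when $n<2+2s$. Together with the known case $p\le p_S$, it gives nonexistence for **every** $p>1$ when $n=2$ and $\frac12\le s<1$, and for the classical equation in $\mathbb R^3_+$.

**Theorem 2.** *For all $n,s,p$ as above, every solution with $\partial_nu\ge0$ is zero. Hence, by the monotonicity results just quoted, every solution bounded on slabs is zero.*

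Theorem 2 is new for $s<1$. Its hypothesis cannot be removed.

**Theorem 3.** *Let $0<s\le1$, and let $k>4+2s$ and $d>3+\frac6{k-2-2s}$ be integers. If $p=\frac{k+2s}{k-2s}$ and $n\ge k+d$, then (1) has a positive solution of polynomial growth.*

Taking $k=7$ and $d=6$, **the unrestricted Liouville statement is false for every $s\in(0,1]$ and every $n\ge13$**. For example, $-\Delta u=u^{9/5}$ has a positive classical solution in $\mathbb R^{13}_+$ that vanishes on the boundary. We do not determine the full set of $(n,s,p)$ for which positive solutions exist.

**Sources of ideas.** Theorem 1 uses a kernel form of the Pohozaev identity, as in [O, MW], and a choice of good spheres in the spirit of [So]. Theorem 3 is a Lyapunov–Schmidt construction with a resonant mode, as in [DMP]. Its mechanism is an elliptic analogue of infinite-time bubbling [CDM].

## 2. The Green function

In Sections 2–4, $u$ is a positive solution, $f=u^p$, and constants depend only on $n,s,p$. Problem (1) is invariant under horizontal translations and under $u\mapsto R^{2s/(p-1)}u(R\,\cdot)$.

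Put $r=|x-y|$ and $D=(r^2+4x_ny_n)^{1/2}$, so that $D\approx r+x_n$. The Green function of $H$ is (see [FW])
$$G(x,y)=c_{n,s}\,r^{2s-n}\int_0^{4x_ny_n/r^2}\tau^{s-1}(1+\tau)^{-n/2}d\tau .$$
With $M(x,y)=c_{n,s}(4x_ny_n)^sD^{-n}$, direct computation gives
$$G\approx (D/r)^{n-2s}M,\qquad \nabla_xG=\frac M{x_n}e_n-\big((n-2s)G+2M\big)\frac{x-y}{r^2}.\tag2$$

We have
$$u(x)=\int_HG(x,y)f(y)\,dy.\tag3$$
Indeed, the maximum principle on the balls $B_R(Re_n)$ gives $u\ge\int Gf$ as $R\to\infty$. The difference is continuous, nonnegative, $s$-harmonic in $H$ and zero outside $H$. If it were nonzero, the boundary Harnack principle [Bo], applied at all scales, would give $u\ge cx_n^s$. This would make $\int Gf$ infinite.

Define $S(x)=\int_HM(x,y)f(y)\,dy$. Then $0<S\le Cu$, and $S\approx S(x)$ on $B_{x_n/2}(x)$. Therefore
$$S(x)\ge cx_n^{2s-n}\int_{B_{x_n/2}(x)}f\ge cx_n^{2s}S(x)^p,\qquad\text{so}\qquad S(x)\le Cx_n^{-2s/(p-1)}.\tag4$$

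For a Lipschitz vector field $X$ with compact support in $H$,
$$\frac1{p+1}\int u^{p+1}\operatorname{div}X+\int\frac{X_n}{x_n}Sf=\frac12\iint\big((n-2s)G+2M\big)\frac{(X(x)-X(y))\cdot(x-y)}{r^2}f(x)f(y).\tag5$$
To prove this, fix a smooth cutoff $\vartheta$ equal to $0$ on $[0,1]$ and $1$ on $[2,\infty)$. Set $u_\varepsilon=\int G\,\vartheta(r/\varepsilon)f$. Then
$$\int fX\cdot\nabla u_\varepsilon=-\int u_\varepsilon\operatorname{div}(fX)\longrightarrow-\frac1{p+1}\int u^{p+1}\operatorname{div}X.$$
Compute the left side by (2) and symmetrize in $x,y$. The term containing $\vartheta'$ has kernel $O(G1_{r\le2\varepsilon})$ on a compact set, so it tends to zero. Dominated convergence gives (5).

## 3. Proof of Theorem 1

**Lemma 4.** *Under the hypotheses of Theorem 1, for every $z\in H$,*
$$\int_{B_{z_n/8}(z)}u^{p+1}\le C\int_{B_{z_n/2}(z)}Sf .$$

*Proof.* By invariance take $z=8e_n$, and center all balls at $z$. Put
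$$F(\rho)=\int_{B_\rho}u^{p+1},\qquad m=\int_{B_4}f,\qquad E=\int_{B_4}Sf .$$
By (4), $m\le C$ and $m^2\le CE$.

Use $X=\eta(x)(x-z)$ in (5), where $0\le\eta\le1$ is radially nonincreasing and supported in $B_2$. Then $\operatorname{div}X\le n\eta$, and
$$\frac{(X(x)-X(y))\cdot(x-y)}{r^2}\ge\frac{\eta(x)+\eta(y)}2-C(1+r^{-1})|\eta(x)-\eta(y)|.$$
If $r\ge1$ and one of the points lies in $B_2$, then $G\le CM$. Since $p>p_S$ means $\frac{n-2s}2>\frac n{p+1}$, we obtain
$$\int\eta u^{p+1}\le CE+C\iint_{r\le1}r^{2s-n-1}|\eta(x)-\eta(y)|f(x)f(y).$$
Take $\eta$ to be the average of $1_{B_{\rho'}}$ over $\rho'\in(\rho,\rho+\varepsilon)$, and let $\varepsilon\to0$. For almost every $\rho\in(1,2)$,
$$F(\rho)\le CE+C\iint_{x\in B_\rho,\ y\notin B_\rho,\ r\le1}r^{2s-n-1}f(x)f(y).\tag6$$

Let $1\le\rho_1<\rho_2\le2$ and $h=\rho_2-\rho_1$. By the one-dimensional Hardy–Littlewood maximal inequality, we can choose $\rho\in(\rho_1,\rho_1+h/2)$ satisfying (6) so that the shells $A_t=B_{\rho+t}\setminus B_{\rho-t}$ satisfy
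$$\int_{A_t}f\le \frac{Ctm}h,\qquad\int_{A_t}u^{p+1}\le\frac{CtF(\rho_2)}h\qquad(0<t\le h/2).$$

Pairs with $r>h/2$ contribute at most $Ch^{-n-1}m^2$ to (6). Pairs with $t/2<r\le t\le h/2$ lie in $A_t\times A_t$. The trivial bound and Young's convolution inequality give
$$\iint_{A_t\times A_t,\ r\le t}f(x)f(y)\le\min\Big\{\Big(\int_{A_t}f\Big)^2,\ Ct^{\frac{2n}{p+1}}\Big(\int_{A_t}u^{p+1}\Big)^{\frac{2p}{p+1}}\Big\}.$$
Take the geometric mean with weight $\theta\frac{p+1}{2p}$ on the second entry, where $0<\theta<1$. These pairs then contribute at most
$$Ch^{-2}\,t^{\,2s-n+1+\theta(n-1)/p}\,m^{2-\theta(p+1)/p}F(\rho_2)^\theta .$$
Since $(n-1-2s)p<n-1$, we can fix $\theta<1$ so that the exponent of $t$ is positive. Also $m^{2-\theta(p+1)/p}\le Cm^{2-2\theta}\le CE^{1-\theta}$. Summing over dyadic $t$,
$$F(\rho_1)\le Ch^{-n-1}E+Ch^{-2}E^{1-\theta}F(\rho_2)^\theta\le\tfrac12F(\rho_2)+Ch^{-C}E .$$
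As $F(2)<\infty$, the standard iteration lemma gives $F(1)\le CE$. ∎

Now put $\beta=2s\frac{p+1}{p-1}$. The hypothesis on $p$ implies $\beta>n-1$. By Lemma 4 and (4), the average of $u^{p+1}$ over $B_{z_n/8}(z)$ is at most $Cz_n^{-\beta}$. A Whitney covering gives
$$\int_{B_1(0)\cap H}x_n^\beta u^{p+1}\le C.\tag7$$

Let $\zeta=(1-|x|)_+$ and $\eta=\zeta^{\beta+1}\vartheta(x_n/\varepsilon)$. Then
$$|\eta(x)-\eta(y)|\le Cr\,(w(x)+w(y)),\qquad w=\zeta^\beta(1+\varepsilon^{-1}1_{x_n\le2\varepsilon}).$$
Hence (5) with $X=\eta e_n$, together with (3), gives $\int\eta Sf/x_n\le C\int wu^{p+1}$. Since $u$ is continuous and vanishes on $\partial H$, letting $\varepsilon\to0$ yields
$$I:=\int\zeta^{\beta+1}\frac{Sf}{x_n}\le C\int\zeta^\beta u^{p+1}<\infty .$$

Let $\gamma\le\frac12$. If $z_n\le\gamma\zeta(z)$, then on $B_{z_n/2}(z)$ we have $\zeta\approx\zeta(z)$ and $x_n\le C\gamma\zeta$. Lemma 4 and a Whitney covering therefore give
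$$\int_{x_n\le\gamma\zeta}\zeta^\beta u^{p+1}\le C\gamma I.$$
By (7), the integral over the remaining region is at most $C\gamma^{-\beta}$. Choosing $\gamma$ small gives $I\le C$. Applied to the rescalings of $u$, this bound says
$$\int_{B_{R/2}(0)\cap H}\frac{Sf}{x_n}\le CR^{n-1-\beta}\to0\qquad(R\to\infty).$$
This contradicts $Sf>0$. ∎

## 4. Proof of Theorem 2

Suppose $v=\partial_nu\ge0$. By (3), for $\tau\ge0$,
$$u(x+\tau e_n)\ge\int_HG(x+\tau e_n,y+\tau e_n)f(y+\tau e_n)\,dy,$$
with equality at $\tau=0$. The integrand is nondecreasing in $\tau$. Fatou's lemma for the difference quotients, together with (2), gives
$$v(x)\ge\int_H G\,pu^{p-1}v\,dy+\frac{S(x)}{x_n}>0.\tag8$$

Let $z=2e_n$ and $\eta=(1-|x-z|)_+^n$. Because $p>1$,
$$\eta(x)\le p\,\eta(y)+C\min(r,1)^n .$$
For $x\in B_1(z)$, (2) gives $G\min(r,1)^n\le CM$. Multiplying (3) by $\eta(x)$, we get
$$\eta(x)u(x)\le\int_HG\,pu^{p-1}\eta u\,dy+C_0\frac{S(x)}{x_n}.$$
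Let $A=\max(\eta u/v)$. At a maximum point, (8) gives $Av\le A(v-S/x_n)+C_0S/x_n$. Hence $A\le C_0$, and $u(z)\le C_0v(z)$.

By invariance, $x_n\partial_nu\ge cu$ throughout $H$. Thus $u(x',x_n)\ge x_n^cu(x',1)$ for $x_n\ge1$, and $m_j=\inf_{B_1(je_n)}u\to\infty$. But (3) gives $m_j\ge cm_j^p$ for $j\ge3$, a contradiction. ∎

## 5. Proof of Theorem 3

We build a solution concentrated on two parallel copies of $\mathbb R^d$. Its cross-sections are $k$-dimensional bubbles of width $\mu(y)$. When the two sheets are closer to each other than to the boundary, the equation for the width is, to leading order, $-\Delta\mu=c_*\mu^{k-2s-1}$ with $c_*>0$. This equation has positive decaying solutions in $\mathbb R^d$.

### 5.1. Notation and potentials

Notation is reset, except for $G$. By adding dummy variables, it suffices to treat $n=k+d$. Write points as $(x,y)\in\mathbb R^k\times\mathbb R^d$, and take $H=\{x_k>-2\}$. Put
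$$a=\frac{k-2s}2>2,\qquad m=\frac1{a-1},\qquad N=2a+2 .$$
Then $ap=a+2s=k-a$, $3a>N$ and $d>3+3m$. For small $\varepsilon>0$ let
$$\rho(y)=(\varepsilon^{-2/m}+|y|^2)^{1/2},\qquad\delta=\rho^{-m}\le\varepsilon,\qquad\text{so that}\quad\delta/\rho=\delta^a .$$
A second small parameter $\kappa$ will be fixed before $\varepsilon$, and always $\varepsilon\le\kappa^2$. Constants depend only on $k,d,s$. The symbol $o(1)$ refers to $\varepsilon\to0$, uniformly in all other data.

For $0\le\sigma\le a+1$ we have $m\sigma\le d-2$, so $\delta^\sigma$ is superharmonic in $\mathbb R^d$. Thus, for every function $\Phi\ge0$,
$$\int \Phi(|y-y'|)\,\delta(y')^\sigma dy'\le\delta(y)^\sigma\int\Phi(|y'|)\,dy'.\tag9$$

If $s<1$, we use the Caffarelli–Silvestre extension [CS]. Let $\zeta=(x,t)\in\Sigma=\mathbb R^k\times[0,\infty)$ and $d\nu=c_st^{1-2s}dx\,dt$, and let $\nu_0$ be Lebesgue measure on $\{t=0\}$. If $s=1$, let $\Sigma=\mathbb R^k$, $\zeta=x$, $t=0$ and $\nu=\nu_0=dx$. In both cases $\nu$ is homogeneous of degree $N$.

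On $\Sigma\times\mathbb R^d$, the equation $\mathcal L\phi=g\nu+f\nu_0$ means
$$\int\nabla\phi\cdot\nabla\varphi\,d\nu\,dy=\int g\varphi\,d\nu\,dy+\int f\varphi\,d\nu_0\,dy$$
for all test functions $\varphi$, which need not vanish at $t=0$. For locally bounded $f,g$, the usual local Hölder and Caccioppoli estimates hold [FKS, JLX].

Normalize $c_s$ so that the Green function $\Gamma$ of $\mathcal L$ restricts on $t=t'=0$ to the fundamental solution of $(-\Delta)^s$. If $D$ denotes the distance between its two arguments, then
$$0\le\Gamma,\qquad \Gamma+D|\nabla_y\Gamma|\le CD^{1-n}(D+t)^{2s-1}.\tag{10}$$
For $s=1$ this is the Newton kernel. For $s<1$ it follows by integrating the Gaussian bound for the heat kernel, which is a product of Euclidean and Bessel heat kernels. A ball of radius $D$ has measure comparable to $D^{n+1}(D+t)^{1-2s}$.

Put $\ell=\delta+|\zeta|$ and $\omega=\delta/\ell$. If $s<1$, fix $b\in(s,\min(2s,1))$ and put $\Theta=(\ell/t)^{1-b}$. If $s=1$, put $\Theta=1$.

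**Lemma 5.** *Let $a\le\sigma\le a+1$, $|g|\le\ell^{-2}\omega^\sigma$ and $|f|\le\ell^{-2s}\omega^\sigma$. Then the potential $\phi=\Gamma(g\nu+f\nu_0)$ satisfies*
$$|\phi|\le C\omega^\sigma,\qquad|\nabla_y\phi|\le C\ell^{-1}\omega^\sigma\Theta .$$

*Proof.* Primes refer to the integration point. In the region $D\le\ell/4$ we have $\ell'\approx\ell$, and (9) lets us replace $\delta'^\sigma$ by $\delta^\sigma$. Over this region, the majorant (10) has integral $O(\ell^2)$ against $d\nu\,dy'$ and $O(\ell^{2s})$ against $d\nu_0\,dy'$. For the gradient the integrals are $O(\ell)$ and $O(\ell^{2s-1}\Theta)$. When $s<1$, the last bound uses $D^{-1}\le t^{b-1}D^{-b}$ on $\{t'=0\}$.

In the region $D\ge\ell/4$, both $\Gamma$ and $\ell|\nabla_y\Gamma|$ are at most $C(\ell+D)^{2s-n}$. Use $\ell'\ge|\zeta'|$ and (9), and integrate in $y'$. The contribution is at most
$$C\delta^\sigma\int(\ell+|\zeta-\zeta'|)^{-2a}\big(|\zeta'|^{-\sigma-2}d\nu+|\zeta'|^{-\sigma-2s}d\nu_0\big)\le C\omega^\sigma,$$
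because $0<\sigma<2a$. ∎

### 5.2. The bubble

Let $U=A(1+|x|^2)^{-a}$ solve $(-\Delta)^sU=U^p$ in $\mathbb R^k$, and also write $U$ for its extension to $\Sigma$. Put
$$Z_i=\partial_{x_i}U\quad(1\le i\le k),\qquad Z_{k+1}=aU+\zeta\cdot\nabla U .$$
We use two known facts, both classical for $s=1$. First, $U$ is a Sobolev extremal [L]. Second, the bounded solutions of $(-\Delta)^sZ=pU^{p-1}Z$ that vanish at infinity are spanned by $Z_1,\dots,Z_{k+1}$ [DDS].

By the first fact, the form
$$Q(\varphi)=\int|\nabla\varphi|^2d\nu-\int pU^{p-1}\varphi^2d\nu_0$$
is nonnegative on a hyperplane of $H^1(\nu)$, whereas $Q(U)<0$. The negative spectrum of its operator in $L^2(\nu)$ is therefore one simple eigenvalue $-\lambda$. Let $Z_0$ be an eigenfunction.

The functions $U$ and $Z_j$, and all their derivatives by $\partial_{x_i}$ and $\zeta\cdot\nabla$, are $O((1+|\zeta|)^{-2a})$. For $U$, this holds because these operators commute with the extension. The trace of $Z_0$ solves $(\lambda-\Delta)^sZ_0=pU^{p-1}Z_0$, so it is a Schwartz function by bootstrapping. For $s<1$, its extension is given by the Fourier multiplier $c\,\tau^sK_s(\tau)$ with $\tau=t(\lambda+|\cdot|^2)^{1/2}$, which gives rapid decay.

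The $Z_j$ are orthogonal for the $L^2(\nu)$ product $\langle\cdot,\cdot\rangle$. Set
$$q_j=\langle Z_j,Z_j\rangle,\qquad I_j=\int pU^{p-1}Z_j\,d\nu_0 .$$
Then $I_1=\dots=I_k=0$ and $I_{k+1}=-a\int U^pd\nu_0<0$.

### 5.3. Reduction to one sheet

Let $x^*=(-1-x_1,x_2,\dots,x_k)$ and $v^*(x,y)=v(x^*,y)$. Let $\chi$ be the indicator of $H\cap\{x_1>-\frac12\}$. For $v$ on $\mathbb R^n$, let $\mathcal Hv$ equal $v$ outside $H$, and equal the $s$-harmonic Poisson integral of these values in $H$. Define, on traces at $t=0$,
$$Tv=v^*-\mathcal H(v+v^*).$$
We shall solve
$$\mathcal Lv=\chi\,(v+Tv)_+^p\,\nu_0\tag{11}$$
and then take $u=v+Tv$.

The Poisson kernel of $H$ is radial in $y-y'$. Its integral in $y'$ is the kernel of the corresponding operator $\mathcal H_k$ in $\mathbb R^k$. Since $|x|^{-a}$ is $s$-superharmonic in $\mathbb R^k$, we have $\mathcal H_k(|x|^{-a})\le\min(|x|^{-a},2^{-a})$. By (9),
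$$|v|\le\delta^a|x|^{-a}\ \text{ for }|x|\ge\tfrac12\quad\Longrightarrow\quad\chi|Tv|\le C\delta^a(1+|x|)^{-a}.\tag{12}$$

Outside $H$ we have $|x|,|x^*|\ge2$. Hence
$$c_0:=A\Big(1-\mathcal H_k\big(|x|^{-2a}+|x^*|^{-2a}\big)(0)\Big)\ge A(1-2^{1-2a})>0,$$
and $c_*:=-c_0I_{k+1}/q_{k+1}$ is positive.

### 5.4. The parameters

From now on primes denote derivatives in $r=|y|$. Let $h=(h_0,\dots,h_{k+1})$ be radial measurable functions on $\mathbb R^d$ with
$$|h_0|\le\kappa^2,\qquad|h_j|\le\kappa\quad(j\ge1).\tag{13}$$
Define radial functions $\xi=(\xi_1,\dots,\xi_k)$, $\mu$ and $e$, regular at the origin, by
$$\begin{aligned}\Delta\xi_i&=\delta^{2a-1}h_i,&\xi_i(\infty)&=0,\\ \Delta\mu+c_*\mu^{2a-1}&=\delta^{2a-1}h_{k+1},&\mu(0)&=\varepsilon,\\ \Delta e+N\frac{\mu'}\mu e'+\frac\lambda{\mu^2}(e-e_*)&=\delta^{a-2}h_0,&e(0)&=e_*(0).\end{aligned}\tag{14}$$
To define $e_*$, write $\xi_{k+1}=\mu$ and introduce, for each $y$, the operator
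$$\mathcal B=\mu'\big(\tfrac N2+\zeta\cdot\nabla\big)+\sum_{i\le k}\xi_i'\partial_{x_i},$$
which is skew-symmetric in $L^2(\nu)$. Then set
$$\lambda q_0e_*=-\mu^{-a}\sum_{i=1}^{k+1}\xi_i'\langle\mathcal BZ_i,Z_0\rangle-c_0I_0\mu^a.\tag{15}$$

**Lemma 6.** *For small $\kappa$, these functions exist globally and, for $j=0,1,2$,*
$$\mu\approx\delta,\qquad|\mu^{(j)}|\le C\delta\rho^{-j},\qquad|\xi^{(j)}|\le C\kappa\delta\rho^{-j},\qquad|e|+\delta|e'|\le C\kappa^2 .$$

*Proof.* The first two equations scale to the case $\varepsilon=1$. Since $\delta^{2a-1}=\rho^{-m-2}$ and $m+2<d$, direct integration gives the bounds for $\xi$.

As a function of $\log r$, $w=r^m\mu$ satisfies
$$\ddot w+(d-2-2m)\dot w-m(d-2-m)w+c_*w^{2a-1}=O(\kappa).$$
We have $2a-1>3\ge\frac{d+2}{d-2}$. So for $h_{k+1}=0$, the regular solution is positive and $(w,\dot w)$ converges to the positive equilibrium [JL]. The linearization there is $\ddot w+(d-2-2m)\dot w+2(d-2-m)w$, which is exponentially stable. By continuous dependence on a fixed interval $[0,r_0]$, the perturbed solution enters a small neighborhood of the equilibrium. By stability it stays near the equilibrium when $\kappa$ is small. This proves the bounds for $\mu$.

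It follows that $|e_*|+\rho|e_*'|\le C\delta^a\le C\kappa^2$. Put $J=r^{d-1}\mu^{N-1}$ and $\mathbf w=(w_1,w_2)=(\sqrt\lambda(e-e_*),\mu e')$. Then $\mathbf w(0)=0$ and
$$w_1'=\frac{\sqrt\lambda}\mu w_2+O(\kappa^2/\rho),\qquad w_2'=-\frac{\sqrt\lambda}\mu w_1-\frac{J'}Jw_2+O(\kappa^2/\rho).$$

Consider the homogeneous system. On $(0,\varepsilon]$ we have $J'\ge0$, so $|\mathbf w|$ is nonincreasing. For $r\ge\varepsilon$, let a dot denote $\mu\,d/dr$. Then $z=J^{1/2}w_1$ satisfies
$$\ddot z+\big(\lambda+O(\mu^2/r^2)\big)z=0,\qquad|z|+|\dot z|\approx J^{1/2}|\mathbf w| .$$
Since $\int_\varepsilon^\infty(\mu^2/r^2)\,dr/\mu\le C$, Gronwall's inequality bounds the propagator from $r_1$ to $r_2$, where $r_2\ge r_1\ge\varepsilon$, by
$$C\big(J(r_1)/J(r_2)\big)^{1/2}\le C(r_1/r_2)^{(d-3-3m)/2}.$$
Here we used $m(N-1)=2+3m$. The last exponent is positive and $\rho\ge\max(r,1)$. Duhamel's formula therefore gives $|\mathbf w|\le C\kappa^2$. ∎

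For a function $F$ on $\Sigma$, write $F^h(\zeta,y)=F((\zeta-\xi(y))/\mu(y))$, where $\xi$ shifts only $x$. Put $\mathcal U=\mu^{-a}U^h$ and $V=p\,\mathcal U^{p-1}$. On $\{t=0\}$ we have $\mathcal U\approx\delta^{-a}\omega^{2a}$ and $V\approx\ell^{-2s}\omega^{2s}$. Also
$$|Z_j^h|+\rho|\nabla_yZ_j^h|+\rho^2|\Delta_yZ_j^h|\le C\omega^{2a}.\tag{16}$$
Moreover,
$$T\mathcal U=\mu(y)^a(c_0+o(1))\qquad\text{for }|x|\le\sqrt\varepsilon.\tag{17}$$
To see this, note that $\mathcal U=A\mu^a|x|^{-2a}(1+o(1))$ for $|x|\ge\frac12$. Within any fixed distance $R$ of $y$, $\mu$ equals $\mu(y)(1+o(1))$. By (9), the rest of the Poisson integral is at most $C\delta(y)^a$ times the mass of the rest of the kernel. This mass tends to zero as $R\to\infty$.

### 5.5. The linear problem

Let $\mathbb X$ be the space of continuous functions on $\Sigma\times\mathbb R^d$ that are radial in $y$ and have $\|\phi\|=\sup|\phi|/\omega^a<\infty$. For each $y$, let $\Pi$ be the $L^2(\nu)$-orthogonal projection onto the span of $Z_0^h,\dots,Z_{k+1}^h$. Since $3a>N$, its integral formula makes sense on $\mathbb X$, and $|\Pi\phi|\le C\|\phi\|\omega^{2a}$. Define
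$$K\phi=\Gamma\big(V\phi\,\nu_0-2\lambda\mu^{-2}\Pi\phi\,\nu\big).$$
With $\tau=\min(s,a-2)>0$, Lemma 5 gives
$$|K\phi|\le C\|\phi\|\omega^{a+\tau},\qquad|\nabla_yK\phi|\le C\|\phi\|\ell^{-1}\omega^{a+\tau}\Theta.\tag{18}$$

**Lemma 7.** *For small $\varepsilon$, the operator $1-K$ is invertible on $\mathbb X$, and its inverse is bounded uniformly in $\varepsilon$ and $h$.*

*Proof.* By the method of continuity, it suffices to prove $\|\phi\|\le C\|\phi-\theta K\phi\|$ for $\theta\in[0,1]$. Suppose instead that $\|\phi\|=1$ and $\|\phi-\theta K\phi\|\to0$ along a sequence with $\varepsilon\to0$.

Choose points $(\zeta_0,y_0)$ where $|\phi|\ge\omega^a/2$. By (18), $\omega\ge c$ at these points. Translate $(\xi(y_0),y_0)$ to the origin and dilate by $1/\mu(y_0)$. Since $\delta/\rho\to0$, the rescaled parameters converge locally uniformly to $\mu=1$ and $\xi=0$. By the local estimates for $K\phi$, a subsequence converges to a function $\phi\not\equiv0$ with
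$$\mathcal L\phi=\theta\big(pU^{p-1}\phi\,\nu_0-2\lambda\Pi\phi\,\nu\big)$$
for some $\theta\in[0,1]$. By (18), $|\phi|\le C(1+|\zeta|)^{-a-\tau}$. Since $b>s$, (18) also shows that $\nabla_y\phi(\cdot,y)$ is bounded in $L^2(\nu)$ uniformly in $y$.

Let $A_\theta$ be the self-adjoint operator in $L^2(\nu)$ with form
$$Q_\theta(\varphi)=(1-\theta)\int|\nabla\varphi|^2d\nu+\theta\big(Q(\varphi)+2\lambda\|\Pi\varphi\|_2^2\big).$$
By §5.2,
$$Q_\theta(\varphi)\ge(1-\theta)\|\nabla\varphi\|_2^2+\theta\lambda\|\Pi\varphi\|_2^2,\tag{19}$$
and $A_\theta$ is nonnegative and injective.

For fixed $y_1$, the difference $\psi(y)=\phi(\cdot,y+y_1)-\phi(\cdot,y)$ is a bounded $L^2(\nu)$-valued weak solution of $\Delta_y\psi=A_\theta\psi$. Let $P$ be the spectral projection of $A_\theta$ onto $[c,1/c]$. The bounded function $\|P\psi\|_2^2$ satisfies $\Delta\|P\psi\|_2^2\ge2c\|P\psi\|_2^2$, so it vanishes. Letting $c\to0$ gives $\psi=0$. Thus $\phi$ is independent of $y$.

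Test the equation with $\eta_R^2\phi$, where $\eta_R$ is a standard cutoff at $|\zeta|\approx R$. Since $R^{-2}\int_{|\zeta|\le2R}\phi^2d\nu\to0$, we get $Q_\theta(\eta_R\phi)\to0$. If $\theta<1$, (19) gives $\phi=0$. If $\theta=1$, it gives $\Pi\phi=0$. Then $\phi$ is a decaying solution of the linearized equation, so $\phi=\Pi\phi=0$. Both cases are contradictions. ∎

### 5.6. The error terms

Let $h$ satisfy (13), and let $\phi\in\mathbb X$ with $\|\phi\|\le\kappa^4$. Put $\psi=eZ_0^h+\phi$ and $v=\mathcal U+\psi$, so that $\|\psi\|\le C\kappa^2$. Equation (11) is equivalent to
$$\mathcal L\phi=V\phi\,\nu_0+g\nu+f\nu_0,\tag{20}$$
where
$$g=\Delta_y(\mathcal U+eZ_0^h)+\lambda\mu^{-2}eZ_0^h,\qquad f=\chi(v+Tv)_+^p-\mathcal U^p-V\psi .$$

We have $\partial_r\mathcal U=-\mu^{-a-1}\sum_{i=1}^{k+1}\xi_i'Z_i^h$. Differentiating again, and using (14) and (16), gives
$$\begin{aligned}g={}&-\mu^{-a-1}\sum_{i=1}^{k+1}\Delta\xi_i\,Z_i^h+\mu^{-a-2}\sum_{i=1}^{k+1}\xi_i'(\mathcal BZ_i)^h\\&+(\delta^{a-2}h_0+\lambda\mu^{-2}e_*)Z_0^h-2\mu^{-1}e'(\mathcal BZ_0)^h+O(\delta^{2a-2}\omega^{2a}).\end{aligned}\tag{21}$$
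In particular, $|g|\le C\delta^{a-2}\omega^{2a}\le C\varepsilon^a\ell^{-2}\omega^a$.

By (12), there is a small fixed $c>0$ such that $|\psi|+|Tv|\le\mathcal U/2$ for $|x|\le c$. Taylor's formula there, and direct estimation elsewhere, give
$$f=V\big(Tv+O(\delta^a(\kappa^4+\ell^{2a}))\big)\ \ (|x|\le c),\qquad|f|\le C\omega^{a+2s}\ \ (|x|\ge c).\tag{22}$$
Since $a>2s$, it follows that $|f|\le C\varepsilon^{2s}\ell^{-2s}\omega^a$ everywhere.

By (12) and (16), $T\psi=\delta^a(O(\kappa^4)+o(1))$ for $|x|\le c$. The integral $\int V|Z_j^h|d\nu_0$ is $O(\delta^{2a})$, and the region $|x|\ge\sqrt\varepsilon$ contributes $o(\delta^{2a})$ to it. Also $\int_{|x|\ge c}\omega^{3a+2s}d\nu_0=O(\delta^{3a+2s})$. Hence (17) and (22) yield
$$\int fZ_j^h\,d\nu_0=\mu^{3a}\big(c_0I_j+O(\kappa^4)+o(1)\big).\tag{23}$$

### 5.7. The fixed point

Define $\tilde\phi=(1-K)^{-1}\Gamma(g\nu+f\nu_0)$. It solves
$$\mathcal L\tilde\phi=V\tilde\phi\,\nu_0-2\lambda\mu^{-2}\Pi\tilde\phi\,\nu+g\nu+f\nu_0.\tag{24}$$
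By Lemmas 5 and 7,
$$\|\tilde\phi\|\le C\varepsilon^{2s},\qquad|\nabla_y\tilde\phi|\le C\varepsilon^{2s}\ell^{-1}\omega^a\Theta.\tag{25}$$

Put $\beta_j(y)=\int\tilde\phi Z_j^h\,d\nu$. Test (24) with $Z_j^h$ times a test function of $y$. A cutoff in $\zeta$ can be removed because $3a>N$. With $\lambda_0=\lambda$ and $\lambda_j=2\lambda$ for $j\ge1$, we obtain
$$-\Delta\beta_j+\lambda_j\mu^{-2}\beta_j=E_j,\tag{26}$$
where
$$E_j=\int gZ_j^h\,d\nu+\int fZ_j^h\,d\nu_0-\int\big(2\nabla_y\tilde\phi\cdot\nabla_yZ_j^h+\tilde\phi\,\Delta_yZ_j^h\big)d\nu .$$
By (16) and (25), the last integral is $O(\varepsilon^{2s}\delta^{N-1}/\rho)=o(\delta^{3a})$. We evaluate the other two by (21) and (23).

*The case $j=0$.* The $e'$ term vanishes because $\langle\mathcal BZ_0,Z_0\rangle=0$. By (15), the $e_*$ term cancels both the second sum in (21) and the term $c_0I_0\mu^{3a}$. Thus
$$E_0=W_0\big(h_0+O(\kappa^4)+o(1)\big),\qquad W_0=q_0\mu^N\delta^{a-2}.\tag{27}$$

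*The case $j\ge1$.* The $e'$ term contributes $O(\kappa^2\delta^{3a})$. For $i,j\ge1$,
$$\langle(\tfrac N2+\zeta\cdot\nabla)Z_i,Z_j\rangle=0,$$
by parity if $i\ne j$ and by skew-symmetry if $i=j$. Moreover $\partial_{x_l}Z_{k+1}=(\frac N2+\zeta\cdot\nabla)Z_l$. So in the second sum of (21), only the products $\xi_i'\xi_l'$ with $i,l\le k$ contribute, and they give $O(\kappa^2\delta^{3a})$. Therefore
$$E_j=-q_j\mu^{a+1}\Delta\xi_j+c_0I_j\mu^{3a}+\delta^{3a}\big(O(\kappa^2)+o(1)\big).$$
By (14) and the definition of $c_*$, this is
$$E_j=W_j\big(h_j+O(\kappa^2)+o(1)\big),\qquad W_j=-q_j\mu^{a+1}\delta^{2a-1}.\tag{28}$$

Set $\tilde h_j=h_j-E_j/W_j$. Fix $\kappa$ small and then $\varepsilon$ small. By (25), (27) and (28), the map $(h,\phi)\mapsto(\tilde h,\tilde\phi)$ sends the convex set defined by (13) and $\|\phi\|\le\kappa^4$ into itself.

Give $h$ the weak-$*$ topology and $\phi$ the topology of locally uniform convergence. The set is then closed and metrizable. Its image is relatively compact, by the Banach–Alaoglu theorem and the local Hölder estimate.

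The map is also continuous. Along a convergent sequence $(h,\phi)$:

- The functions $\mu,\xi,e$ converge in $C^1_{loc}$, and their Laplacians converge locally weak-$*$. This follows from Lemma 6 and uniqueness in (14).
- Hence $f$ converges pointwise and $g$ converges locally weak-$*$, under the uniform majorants above.
- Every limit point of $\tilde\phi$ solves the limiting integral equation, so $\tilde\phi$ converges by Lemma 7.
- By (26), $E_j$ converges in distributions. Since $\tilde h$ is bounded and $W_j$ converges locally uniformly, $\tilde h$ converges weak-$*$.

The Schauder–Tychonoff theorem gives a fixed point. At this point $E_j=0$ for all $j$. Since $|\beta_j|\le C\delta^N\to0$ at infinity, the maximum principle in (26) gives $\beta_j=0$. Hence $\Pi\phi=0$, equation (24) becomes (20), and $v$ solves (11).

### 5.8. Conclusion

Let $F=\chi(v+Tv)_+^p$. Then $F\not\equiv0$ and $0\le F\le C(\mathcal U^p+\omega^{a+2s})$. The potential $\Gamma(F\nu_0)$ is finite, by Lemma 5 and the bound $\int\mathcal U^pdx\le C$.

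The difference $v-\Gamma(F\nu_0)$ is annihilated by $\mathcal L$. The averages of both $|v|$ and $\Gamma(F\nu_0)$ over large balls about the origin tend to zero. For $v$ this follows from $|v|\le C(|\zeta|^{-2a}+|\zeta|^{-a})$, and for the potential it follows by dominated convergence. The local boundedness estimate then gives $v=\Gamma(F\nu_0)$. So the trace of $v$ is the Riesz potential of $F$.

On $\mathbb R^n$, set
$$u=v+Tv=(v+v^*)-\mathcal H(v+v^*).$$
This function is continuous, vanishes outside $H$, and satisfies $u^*=u$. The bound on $v$ gives $\int|u|(1+|x|+|y|)^{-n-2s}<\infty$.

The Green function of $H$ is the Riesz kernel minus its Poisson integral. Hence $u=\int_HG\,(F+F^*)>0$ in $H$. Since $u^*=u$, we have $F+F^*=u^p$ almost everywhere in $H$. By interior regularity, $u$ is a positive solution of (1). Finally,
$$\sup_xu(x,y)\approx\delta(y)^{-a}=\rho(y)^{a/(a-1)},$$
so $u$ has polynomial growth. ∎
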